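# Quantum invariants of 4-dimensional 2-handlebodies are homeomorphism invariants

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every unimodular finite ribbon category defines an invariant of 4-dimensional 2-handlebodies up to 2-deformation. It has been open whether some such invariant distinguishes diffeomorphic handlebodies, or detects an exotic smooth structure. We prove that none does, in any characteristic. We also prove that the Quinn-type invariants of 2-complexes defined in finite symmetric tensor categories are simple homotopy invariants. They therefore cannot disprove the generalized Andrews–Curtis conjecture.

## 1. Introduction

A *2-handlebody* is a connected oriented smooth 4-manifold built from a ball with 1- and 2-handles. A *2-deformation* is a sequence of isotopies, handle slides, and creations or cancellations of 1/2-handle pairs. Gompf [Go91] conjectured that certain 2-handlebodies diffeomorphic to $B^4$ cannot be 2-deformed to $B^4$. The generalized Andrews–Curtis conjecture, which is expected to be false, says that simple homotopy equivalent 2-complexes are related by the analogous moves.

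Quinn [Qu] introduced quantum invariants of 2-complexes in order to find a counterexample. Bobtcheva–Messia [BM] and Beliakova–De Renzi [BD] developed the four-dimensional version. In [BD], every unimodular finite ribbon category $\mathcal C$ gives a 2-deformation invariant $J=J_{\mathcal C}$. These invariants were proposed as tools for Gompf's conjecture and for detecting exotic smooth structures [BD, BBDP].

### Previous results

- If $\mathcal C$ is factorizable, $J$ depends only on the boundary and signature. If $J(S^2\times D^2)\ne0$, it is a diffeomorphism invariant [BD].
- Semisimple oriented field theories do not detect exotic closed 4-manifolds (Reutter [Re]). Nor do the "chromatic compact" theories of Costantino–Geer–Haïoun–Patureau-Mirand, who leave their "chromatic non-degenerate" theories as candidates [CGHP].
- Stabilization arguments do not cover the general case. Décoppet and Haïoun [DH] found invariants vanishing on punctured $\mathbb{CP}^2$, $\overline{\mathbb{CP}}{}^2$ and $S^2\times S^2$, and proposed them as candidates for detecting exotic structures.
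- For 2-complexes, Bobtcheva–Quinn [BQ] showed that Quinn's Lie-type invariants cannot detect contractible counterexamples. Müller excluded invariants with a certain exponent property (see [BM, §1.1]). Khovanov–Krushkal–Nicholson [KKN] treated unitary theories.

### New results

We allow a $\mathcal C$-coloured ribbon graph $\Gamma$ in the boundary. Precise definitions are in §2.

**Theorem A.** *Let $\mathcal C$ be a unimodular finite ribbon category over an algebraically closed field. If two 2-handlebodies $W,W'$ are orientation-preservingly homeomorphic, then $J(W)=J(W')$.*

*More generally, let $h:W\to W'$ be an orientation-preserving simple homotopy equivalence that restricts to a diffeomorphism of boundaries. Suppose that the Kervaire class of its normal invariant, in $H^2(W',\partial W';\mathbb Z/2)$, vanishes. Then $J(W,\Gamma)=J(W',h\Gamma)$ for every $\Gamma$.*

Thus $J=1$ on Gompf's balls, and $J$ separates no exotic pair. Colouring the open components of a Kirby tangle gives a graph $\Gamma$, so the theorem also covers the functor $J_4$ of [BD] on arbitrary morphisms.

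Bobtcheva [Bo] proved that field theories on 2-complexes correspond to unimodular cocommutative Hopf algebras.

**Theorem B.** *The invariant of 2-complexes defined by a unimodular cocommutative Hopf algebra in a finite symmetric tensor category is a simple homotopy invariant. The same holds relative to a wedge of boundary circles.*

This includes finite-dimensional Hopf algebras and superalgebras, and the Gelfand–Kazhdan categories used by Quinn. A by-product concerns closed manifolds.

**Corollary C.** *For a chromatic non-degenerate unimodular finite ribbon category, the invariant of [CGHP] agrees on orientation-preservingly homeomorphic closed connected 4-manifolds.*

We do not decide the conjectures of Gompf or Andrews–Curtis themselves.

### Method

Our algebraic setting resembles that of Pfeiffer's treatment of 2-groups [Pf]. Tannaka–Kreĭn duality replaces a symmetric category by a commutative Hopf algebra. Groups and 2-groups can then be transported along functors that preserve finite limits, and fibre products of groups correspond to pushouts of algebras.

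Applied to the transparent objects of $\mathcal C$, this gives a group object $G$. We write $J$ as a pairing of two factors. The first is a product of delta functions of the relators, and we show that it is controlled by Whitehead torsion. The second is a function on $\operatorname{Hom}(\pi_1,G)$, so it is defined only after passing to a pushout. It survives stabilization by $S^2\times S^2$ even when $J$ does not.

## 2. Conventions and quoted results

The ground field is algebraically closed. Tensor categories have simple unit. Ideals are subobjects, and the product of two ideals is the image of their tensor product. Formulas with elements abbreviate composites of structure morphisms.

We use two algebraic theorems.

**(H)** [BKLT] A Hopf algebra $H$ in a braided finite tensor category has an invertible antipode and an invertible object of integrals $T$. There are left and right integrals $T\to H$ and left and right cointegrals $H\to T$, each universal of its kind. The composite of any of these integrals with any of these cointegrals is invertible. Each cointegral, composed with multiplication, is a non-degenerate pairing.

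**(R)** [CSZ] An algebra in a finite tensor category has a largest nilpotent ideal, and the quotient by it is a finite product of simple algebras.

**The coend.** Let $L=\int^{X}X^*\otimes X$, with structure maps $\iota_X$. It is a Hopf algebra $(L,\mu,\eta,\Delta,\varepsilon,S)$ in $\mathcal C$ [KL]. Every object has a natural coaction $\rho_X:X\to X\otimes L$, and
$$\Delta\iota_X=(\iota_X\otimes \mathrm{id})(\mathrm{id}\otimes\rho_X).$$
The double braiding of two objects is obtained from their coactions using a Hopf pairing $\omega:L\otimes L\to\mathbf 1$. Unimodularity gives a two-sided integral $\Lambda:\mathbf 1\to L$ [Sh]. We normalize the cointegral $\lambda$ by $\lambda\Lambda=1$.

**The invariant.** Build $W$ on $B^3\times[0,1]$, attaching handles on the side of $B^3\times\{1\}$, and write $\partial_+$ for that side of the boundary. Maps between handlebodies are understood to be the identity on the rest of the boundary. For empty $\Gamma$ this can always be arranged by isotopy.

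Attaching the $n$ 1-handles gives $W_1$. The 2-handles are attached along a framed link $K=K_1\cup\dots\cup K_m$ in $Y=\partial_+W_1$. Fix an arc in the sphere $\partial Y$, called the *base*. The graph $\Gamma\subset\partial_+W$ may have free ends on the base, with total colour $X$.

To evaluate a coloured graph in $Y$, draw the 1-handles as dotted circles. Insert $(\mathrm{id}\otimes\lambda)\rho_V$ on the bundle $V$ of strands through each dotted circle, and apply the Reshetikhin–Turaev functor. The result is invariant under isotopy in $Y$ and under local relations in $\mathcal C$.

A *basing* of $K$ consists of an ordering, orientations, and disjoint framed whiskers joining the base to the components. Cut each component at the end of its whisker and lead both ends along the whisker to the base. Evaluation is dinatural in the colours of the resulting arcs, so it defines
$$\langle K,\Gamma\rangle:L^{\otimes m}\otimes X\to\mathbf 1 .$$
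Put
$$J(W,\Gamma)=\langle K,\Gamma\rangle\circ(\Lambda^{\otimes m}\otimes \mathrm{id}_X).$$
This is the diagrammatic form of the invariant of [BD], written with the coend instead of its dual. It is independent of the basing and invariant under 2-deformations.

We use the standard dictionary [KL]. Parallel arcs correspond to $\mu$, concatenation to $\Delta$, a trivial arc to $\varepsilon$, and reversal to $S^{\pm1}$. A 0-framed Hopf link corresponds to $\omega$.

## 3. Delta functions of relators

Let $A$ be a commutative Hopf algebra in a finite symmetric tensor category. Write $A^+=\ker\varepsilon$, and let $\delta:D\to A$ be its integral. For a commutative algebra $B$, let $G(B)$ be the group of algebra maps $A\to B$ under convolution. The functor $G$ preserves finite limits.

A tuple $r\in G(B)^m$ is the same as an algebra map $r:A^{\otimes m}\to B$. Put
$$I_r=\sum_j r_j(A^+)B,\qquad \delta(r)=r\circ\delta^{\otimes m}:D^{\otimes m}\to B.$$
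The image of $\delta(r)$ annihilates $I_r$.

**Lemma 1.** *If $I_r=I_{r'}=I$ and $r\equiv r'\pmod{I^2}$, then $\delta(r)=\delta(r')$.*

*Proof.* Let $\mathfrak m$ be the augmentation ideal of $A'=A^{\otimes m}$. By (R), there is an ideal $\mathfrak n$ with $\mathfrak m+\mathfrak n=A'$ and $\mathfrak m\mathfrak n$ nilpotent. A high power $\mathfrak a$ of $\mathfrak n$ satisfies $\mathfrak m+\mathfrak a=A'$ and is killed by a power of $\mathfrak m$.

Let $d\ge0$ be maximal with $\mathfrak m^d\mathfrak a\ne0$. By (H), the annihilator of $\mathfrak m$ is the simple object $\operatorname{im}\delta^{\otimes m}$. Hence
$$\operatorname{im}\delta^{\otimes m}=\mathfrak m^d\mathfrak a\subset\mathfrak m^d.$$
Replacing one factor at a time in a product of $d$ factors gives $(r-r')(\mathfrak m^d)\subset I^{d+1}$. So the image $U$ of $\delta(r)-\delta(r')$ lies in $I^{d+1}=r(\mathfrak m^{d+1})B$, and is killed by $r(\mathfrak a)$. It is also killed by $I$, which contains $r(\mathfrak m)$. Since $\mathfrak m+\mathfrak a=A'$, we get $U=0$. ∎

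**Lemma 2.** *For any ideal $I\subset B$, the kernel of $G(B/I^2)\to G(B/I)$ is abelian.*

*Proof.* The square-zero algebra $\mathbf 1\oplus I/I^2$ is an internal category in commutative algebras, with object of objects $\mathbf 1$ and composition given by addition. The functor $G$ sends it to a strict 2-group whose group of objects is trivial. Hence $G(\mathbf 1\oplus I/I^2)$ is abelian, by the Eckmann–Hilton argument. The kernel in question is the image of this group.

Explicitly, $(\eta\varepsilon+\alpha)*(\eta\varepsilon+\beta)=\eta\varepsilon+\alpha+\beta$ whenever $\alpha$ and $\beta$ take values in $I/I^2$. ∎

Let $F$ be a free group and $\Phi=F\times\langle z\mid z^2\rangle$. Fix a homomorphism $\Phi\to G(B)$, which we omit from the notation. For a normal subgroup $N\subset\Phi$, conjugation makes $N^{\rm ab}$ a module over $\pi=\Phi/N\langle z\rangle$. If $r\in N^m$ normally generates $N$, then $I_r$ is the smallest ideal $I$ for which $N$ maps trivially to $G(B/I)$. It therefore depends only on $N$.

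**Proposition 3.** *Let $r,r'\in N^m$ both normally generate $N$. Suppose $r'_i=\sum_jM_{ij}r_j$ in $N^{\rm ab}$, where $M\in GL_m(\mathbb Z\pi)$ is trivial in $K_1(\mathbb Z\pi)$. Then $\delta(r)=\delta(r')$.*

*Proof.* We may add a free generator $y$ to $F$, replace $B$ by $B\otimes A$, send $y$ to the inclusion of the new factor, and append $y$ to both tuples. This replaces $M$ by $M\oplus1$. It tensors both $\delta(r)$ and $\delta(r')$ with the nonzero monomorphism $\delta$, so it does not affect their equality. We may therefore assume that $M$ is a product of matrices $1\pm ge_{ij}$, with $g\in\pi$ and $i\neq j$.

Such a matrix is realized by the move $r_i\mapsto r_i\,gr_j^{\pm1}g^{-1}$. This move preserves $N$. It does not change $r_i$ modulo $I_{r_j}$, and $r_j\delta$ annihilates $I_{r_j}$, so it preserves $\delta(r)$.

After these moves we have $r'_i\in r_i[N,N]$ for all $i$. By Lemma 2, $r'\equiv r\pmod{I^2}$. Now apply Lemma 1. ∎

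The reduction to commutators of consequences of the relators is classical in two-dimensional homotopy theory; see [HMS].

**Proof of Theorem B.** Let $A$ be the dual of the given Hopf algebra. Here $D=\mathbf 1$, and we let $\lambda_A$ be the cointegral with $\lambda_A\delta=1$. Consider a presentation with $s$ boundary generators, $n$ further generators, and relators $r$. Send the generators to the inclusions of the factors of $B=A^{\otimes(s+n)}$, and send $z$ to $1$. The invariant is
$$(\mathrm{id}^{\otimes s}\otimes\lambda_A^{\otimes n})\circ\delta(r).$$
It is unchanged by 2-deformations [Bo].

Suppose two such complexes are simple homotopy equivalent relative to the boundary circles. Add the non-boundary generators of each presentation to the other, with defining relators given by the isomorphism on $\pi_1$. These are 2-deformations. The equivalence is now homotopic to a map that is the identity on the common 1-skeleton.

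The two tuples of relators thus normally generate the same $N$. The matrix $M$ of the map on cellular 2-chains of universal covers is invertible, has zero Whitehead torsion, and satisfies $r'=Mr$ in $N^{\rm ab}$. By conjugating and possibly inverting one relator, we make $M$ trivial in $K_1(\mathbb Z\pi)$. Proposition 3 finishes the proof. ∎

## 4. Factoring the integral

An object of $\mathcal C$ is *transparent* if its double braiding with every object is trivial. These objects form a finite symmetric tensor category, closed under subquotients.

From now on, $A\subset L$ is the sum of the images of $\iota_X$ over transparent $X$. It is a transparent Hopf subalgebra. Because transparent strands pass through all others, $A$ is central in $L$, and $\omega$ equals $\varepsilon\otimes\varepsilon$ on $A\otimes L$ and on $L\otimes A$. Let $\delta:D\to A$ be its integral.

Let $R\subset L$ be the radical of $\omega$ in the first variable. It is a Hopf ideal. Write $p:L\to\bar L=L/R$. Choose a right integral $\bar\Lambda:T\to\bar L$ and a cointegral $\bar\lambda:\bar L\to T$ with
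$$(\mathrm{id}\otimes\bar\lambda)\Delta=\eta\otimes\bar\lambda,\qquad \bar\lambda\bar\Lambda=\mathrm{id}_T.$$

**Proposition 4.**

1. *$R=A^+L$, and $\omega$ induces a non-degenerate pairing $\bar\omega$ on $\bar L$.*
2. *Multiplication by $\delta$ induces a monomorphism $u:D\otimes\bar L\to L$. There is an isomorphism $D\otimes T\cong\mathbf 1$ under which $u(\mathrm{id}\otimes\bar\Lambda)=\Lambda$.*
3. *$T$ is transparent, $\bar\Lambda$ is two-sided, and $\zeta=\bar\omega(\bar\Lambda\otimes\bar\Lambda):T\otimes T\to\mathbf 1$ is invertible.*

Part (1) is due to Décoppet [De]. We give a direct proof because its ingredients are needed for (2).

*Proof.* Put $\kappa=(\mathrm{id}\otimes\bar\lambda p)\Delta:L\to L\otimes T$. We first show that $\kappa$ takes values in $A\otimes T$.

For $X\in\mathcal C$, let $X_0\subset X$ be the subobject of coinvariants of the coaction $(\mathrm{id}\otimes p)\rho_X$. It is transparent, because double braidings are computed by $\omega$. By the cointegral identity, $(\mathrm{id}\otimes\bar\lambda p)\rho_X$ takes values in $X_0\otimes T$. So $\kappa\iota_X$ takes values in $\iota_X(X^*\otimes X_0)\otimes T$. By dinaturality this lies in $\operatorname{im}(\iota_{X_0})\otimes T\subset A\otimes T$.

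(1) Let $P=p^{-1}(\operatorname{im}\bar\Lambda)$, with its epimorphism $q:P\to T$. In the braided algebra $L\otimes L$ we have
$$(S(t_{(1)})\otimes1)\,\Delta(t_{(2)}x)=(1\otimes t)\,\Delta(x).$$
Restrict $t$ to $P$ and apply $\mathrm{id}\otimes\bar\lambda p$. Since $\bar\Lambda$ is a right integral, we obtain
$$S(t_{(1)})\,\kappa(t_{(2)}x)=c_{T,L}(q(t)\otimes x),$$
where $c$ is the braiding. Now $(\varepsilon\otimes\mathrm{id})\kappa=\bar\lambda p$ vanishes on the ideal $R$, so $\kappa(R)\subset A^+\otimes T$. Restricting $x$ to $R$ gives $R\subset LA^+=A^+L$.

Conversely, $A^+L$ lies in the radical of $\omega$ in each variable. So $R=A^+L$, and $\omega$ descends to $\bar L\otimes\bar L$. The induced map from $\bar L$ to its dual is a monomorphism, hence an isomorphism by length.

(2) The map $u$ exists because $\delta A^+=0$. Since $p|_A=\eta\varepsilon$ and $\kappa(L)\subset A\otimes T$, we have
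$$\kappa(\delta y)=\delta\,\kappa(y)=\delta\otimes\bar\lambda p(y).$$
Thus $\ker u=D\otimes\mathfrak j$, where $\mathfrak j$ is a right ideal on which $\bar\lambda$ vanishes. By (H), $\mathfrak j=0$. Therefore $u(\mathrm{id}\otimes\bar\Lambda)$ is a nonzero right integral of $L$ with invertible source. It equals $\Lambda$ under an isomorphism $D\otimes T\cong\mathbf 1$.

(3) We have $T\cong D^*$, which is transparent. Centrality of $A$ makes $u$ a bimodule map. Since $u$ is a monomorphism and $\Lambda$ is two-sided, $\bar\Lambda$ is two-sided. Finally, the non-degenerate Hopf pairing $\bar\omega$ turns $\bar\Lambda$ into a nonzero cointegral. By (H), this cointegral is invertible on $\bar\Lambda$. ∎

**Proof of Corollary C.** Chromatic non-degeneracy means that a 0-framed meridian coloured by $\Lambda$ acts by a nonzero map on the projective cover of $\mathbf 1$. Hence $p\Lambda$ is a nonzero integral of $\bar L$, and Proposition 4(3) gives $\omega(\Lambda\otimes\Lambda)\neq0$. Up to normalization, this is the value of the invariant on $S^2\times S^2$.

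The invariant is multiplicative under connected sum [CGHP]. Homeomorphic oriented 4-manifolds become diffeomorphic after adding the same number of copies of $S^2\times S^2$ [Go84]. The result follows by cancellation. ∎

## 5. Factoring the invariant

Consider framed arcs in $Y$ with both ends on the base, modulo isotopy and crossing changes. Under concatenation they form the group
$$\Phi=F\times\langle z\mid z^2\rangle.$$
Here $F$ is freely generated by arcs $x_1,\dots,x_n$ running over the 1-handles, and $z$ is a trivial arc with one full twist. Indeed, the class of an arc is determined by its homotopy class and the parity of its framing, measured with a spin structure on $Y$.

Let $B=A^{\otimes n}$. Define $\Phi\to G(B)$ by sending $x_i$ to the inclusion of the $i$th factor, and $z$ to the character $A\to\mathbf 1\to B$ induced by the twist $\theta$. On transparent objects $\theta$ is monoidal and $\theta^2=1$. So this character is multiplicative and has square $1$. It is central by naturality of $\theta$.

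Given $g_1,\dots,g_s\in\Phi$, add arcs of these classes to the diagram of $(K,\Gamma)$ and colour them by transparent objects. Their crossings do not matter, so we obtain a morphism
$$\langle g_1,\dots,g_s\mid K,\Gamma\rangle:A^{\otimes s}\otimes L^{\otimes m}\otimes X\to\mathbf 1.$$
Regarding $g=(g_1,\dots,g_s)$ as an algebra map $A^{\otimes s}\to B$, we have
$$\langle g_1,\dots,g_s\mid K,\Gamma\rangle=\langle x_1,\dots,x_n\mid K,\Gamma\rangle\circ(g\otimes\mathrm{id}).\tag{1}$$
To see this, write each $g_i$ as a word. Split its arc into letters using $\Delta$, reverse the inverse letters using $S$, and evaluate the letters $z$. Then merge the parallel copies of each $x_j$ using $\mu$. These operations compose to the map $g$.

Let $r_j\in\Phi$ be the class of the based component $K_j$. Let $N$ be the normal closure of the $r_j$, and let $Q\subset B$ be the annihilator of $I_r$. Neither $N$ nor $Q$ changes under rebasing, handle slides, or adding split 0-framed Hopf links. The group $\pi=\Phi/N\langle z\rangle$ is $\pi_1(W)$.

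**Proposition 5.** *The restriction of $\langle x_1,\dots,x_n\mid K,\Gamma\rangle$ to $Q\otimes L^{\otimes m}\otimes X$ descends to $\bar L$ in each $L$-slot. Inserting $\bar\Lambda$ in all these slots defines*
$$f(K,\Gamma):Q\otimes T^{\otimes m}\otimes X\to\mathbf 1.$$
*Under the fixed isomorphism $D^{\otimes m}\otimes T^{\otimes m}\cong\mathbf 1$,*
$$J(W,\Gamma)=f(K,\Gamma)\circ(\delta(r)\otimes\mathrm{id}).\tag{2}$$

*Proof.* Multiplication by $A$ in slot $j$ adds a transparent parallel copy of $K_j$. By (1), this amounts to multiplication in $B$ through $r_j:A\to B$. Since $r_j(A^+)$ kills $Q$, the restricted morphism kills $A^+L=R$ in slot $j$.

For (2), write $\Lambda$ as $\delta t$ with $t$ in $P$, using Proposition 4(2). This is permitted because $q:P\to T$ is an epimorphism. By (1), the $m$ factors $\delta$ combine to $\delta(r)$, which takes values in $Q$. ∎

A *standard basing* of a split 0-framed Hopf link is obtained from the diagram defining $\omega$ by moving the ball containing the link along a path from the base. The two whiskers trail along that path.

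**Lemma 6.**

1. *Changing one whisker by $g\in\Phi$ multiplies $f$ by a unit $\chi_g\in\operatorname{Hom}(\mathbf 1,B)$. The map $g\mapsto\chi_g$ is a homomorphism, independent of the diagram and of the component.*
2. *Reversing a component by the diagram of $S^{\pm1}$ multiplies $f$ by $\nu^{\pm1}$, for a fixed nonzero scalar $\nu$. Transposing adjacent components multiplies $f$ by a fixed sign.*
3. *Sliding an edge of $\Gamma$, or a component of $K$, over another component preserves $f$, when the whiskers are retained.*
4. *Adding a split Hopf link with a standard basing tensors $f$ with $\zeta$.*

*Proof.* (1) Let $w,w'$ be the two whiskers. After an isotopy they end at the same point of $K_j$. Let $\ell$ run out along $w'$ and return parallel to $w$; its class is $g$. A strand following $w'$ is isotopic to one that follows $\ell$, turns near the base, and then follows $w$.

Consequently, the evaluation with $w'$ is the evaluation with $w$ and the extra arc $\ell$, precomposed with $\rho_L:L\to L\otimes L$. Here we use the naturality of $\rho$ with respect to the maps $\iota_X$.

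Regard $\ell$ as part of the graph. Slot $j$ still descends to $\bar L$, and naturality gives
$$\rho_{\bar L}\bar\Lambda=(\bar\Lambda\otimes\mathrm{id})\rho_T.$$
Since $T$ is invertible and transparent, $\rho_T=\mathrm{id}_T\otimes\chi$ for a grouplike $\chi:\mathbf 1\to A$. By equation (1), the arc $\ell$ contributes $\chi_g=g\circ\chi$. In particular, crossing changes involving a whisker do not affect $f$.

(2) Since $\bar\Lambda$ is two-sided, $S\bar\Lambda=\nu\bar\Lambda$ for some $\nu\ne0$. A transposition contributes $c_{T,T}=\pm1$.

(3) Suppose a strand coloured by $V$ slides over $K_j$. Move the foot of the band to the end of the whisker of $K_j$. Then pull the strand along the band and the whisker to the base. By part (1), we may ignore crossings with whiskers. In this position, the slide inserts the morphism
$$(\mathrm{id}_V\otimes\mu)(\rho_V\otimes\mathrm{id}_L):V\otimes L\to V\otimes L.$$
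After descent in slot $j$, this morphism fixes $\mathrm{id}_V\otimes\bar\Lambda$, because $\bar\Lambda$ is an integral and $(\mathrm{id}\otimes\varepsilon)\rho_V=\mathrm{id}$. This holds for every $V$, so it also applies when the strand belongs to another component of $K$.

(4) Retract the Hopf link to the base. It contributes $\omega$, and hence $\zeta$. ∎

## 6. A normal form for the two handlebodies

Let $h$ satisfy the general hypotheses of Theorem A. The next lemma is a standard surgery argument (compare [Wa, Da]). We include the proof because we need its two additional conclusions.

**Lemma 7.** *For some $a\ge1$, the map $h|_{\partial W}$ extends to a diffeomorphism*
$$V:=W\,\#\,a(S^2\times S^2)\;\cong\;W'\,\#\,a(S^2\times S^2)$$
*with the following properties.*

1. *The $2a$ added spheres span the same submodule $\Sigma\subset\pi_2(V)$ in both descriptions.*
2. *Including the spine of $W'$ in $V$ and then collapsing onto $W$ gives a simple homotopy equivalence.*

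*Proof.* The groups $\pi_i(G/O)$ for $i=1,2,3,4$ are $0,\mathbb Z/2,0,\mathbb Z$, and the last is detected by the signature. (In this proof $G/O$ is the classifying space of surgery theory.) Since the Kervaire class vanishes, the normal invariant of $h$ in $[W'/\partial W',G/O]$ comes from the top cell. The signatures of $W$ and $W'$ agree, so it is zero.

Thus there is a smooth normal bordism $\Psi:\Omega^5\to W'$, relative to the boundary, from $h$ to $\mathrm{id}_{W'}$. Make $\Psi$ 2-connected by surgery below the middle dimension. Both ends of $\Omega$ then induce isomorphisms on $\pi_1$. Handle trading leaves only 2- and 3-handles, and they are equal in number because $\chi(W)=\chi(W')$. Let $V$ be the middle level.

The 2-handles are attached along null-homotopic circles in $W$. Since $h$ is onto on $\pi_2$, we can choose spanning discs so that $\Psi$ kills each sphere formed by a disc and a core. We make the discs embedded and disjoint by pushing double points off their boundaries. Since $\Psi$ is a normal map, $w_2(\Omega)$ vanishes on these spheres.

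Hence $V=W\#a(S^2\times S^2)$, and $\Psi$ kills all the added spheres. As $V\simeq W\vee\bigvee_{2a}S^2$, the map $\Psi|_V$ is homotopic to the collapse onto $W$ followed by $h$.

The same argument from the other end identifies $V$ with $W'\#a(S^2\times S^2)$, and $\Psi|_V$ with the collapse onto $W'$. Both sets of spheres therefore span the kernel of $\Psi_*$ on $\pi_2(V)$. The map in (2) is a homotopy inverse of $h$, so it is simple. ∎

Write $H^l$ for $l$ split 0-framed Hopf links. The 2-handles attached along a based link give a basis of the second homology relative to $W_1$, with $\mathbb Z\pi$ coefficients. A sequence of slides identifies these modules, and so gives a change-of-basis matrix. Determinants are taken in $\mathbb Z[\pi^{\rm ab}]$.

**Proposition 8.** *After 2-deformations, $W$ and $W'$ have the same 1-handlebody, their links $K,K'$ have the same number $m\geq2$ of components, and the following hold for some $l$.*

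1. *The diagrams $(K\sqcup H^l,\Gamma)$ and $(K'\sqcup H^l,h\Gamma)$ are related by isotopies and slides over 2-handles.*
2. *The Hopf links have standard basings with the following property. Choose any basings of $K$ and $K'$. Let $E$ express the primed basis in terms of the unprimed one, and let $M$ be its $(K',K)$ block. Then $M$ is invertible, has zero Whitehead torsion, and satisfies $\det M=\det E$.*

Part (1) is in the spirit of Kirby [Ki] and Fenn–Rourke [FR].

*Proof.* **Step 1: Cerf's theorem.** The manifold $V$ has two handle decompositions, given by $K\sqcup H^a$ and $K'\sqcup H^a$. We use Cerf's theorem in its usual form without extra 0- or 4-handles ([Ce, Ki]; [GS, Theorem 4.2.12 and §5.1]). After adding cancelling 1/2- and 2/3-pairs, the two decompositions are related by isotopies and handle slides.

Absorb the 1/2-pairs and the 1-handle slides into 2-deformations of $W$ and $W'$. Add enough pairs that both links have at least two components. Each 2/3-pair adds a split 0-framed unknot.

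We obtain links $K\sqcup H^a\sqcup U$ and $K'\sqcup H^a\sqcup U'$ in the same $Y$, related by isotopies and slides. Here $U$ and $U'$ are unlinks with $b$ components. Both links describe the same 2-handlebody $V_2\subset V$. The two systems of 3-handle attaching spheres in $\partial_+V_2$ are related by isotopies and slides. By general position, the graph misses these spheres throughout.

**Step 2: replacing the 3-handles.** Add a 0-framed meridian $\gamma'_i$ to each $U'_i$. The primed link becomes $K'\sqcup H^{a+b}$. Each meridian meets its own attaching sphere once and misses the others. Carry the meridians through the moves of Step 1.

This duality with the spheres can be maintained by slides. When sphere $i$ slides over sphere $j$, it acquires one intersection with the $j$th curve. Slide the $j$th curve over the $i$th, along an arc in the new sphere, to remove that intersection.

We reach a link $K\sqcup H^a\sqcup U$ together with curves $\gamma_i$, where each $U_i$ is a 0-framed meridian of $\gamma_i$. Slides preserve the normal closure of the components in $\Phi$, so the class of each $\gamma_i$ lies in $N$. Slide $\gamma_i$ over components of $K$ until its class in $\Phi$ is trivial.

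Now $\gamma_i$ can be turned into a split 0-framed unknot by isotopies and crossing changes. Each crossing change is realized by sliding the other strand over $U_i$. These slides do not change the isotopy class of $K\cup H^a\cup\Gamma$. This proves (1), with $l=a+b$.

**Step 3: the matrix.** Choose any standard basings on the Hopf links. Consider the filtration
$$\langle U\rangle\subset\langle U,H^a\rangle\subset\langle U,H^a,K\rangle\subset\langle U,H^a,K,\gamma\rangle.$$
Its third term is $H_2(V_2,W_1;\mathbb Z\pi)$. Its first two terms are the preimages of $0$ and of $\Sigma$ under the map to $H_2(V,W_1;\mathbb Z\pi)$. By Lemma 7(1), it agrees with the primed filtration. The slides of Step 2 preserve it.

So $E$ is block triangular, with diagonal blocks $M_U,M_H,M,M_\gamma$. The block $M$ is the matrix, relative to $W_1$, of the map in Lemma 7(2). It is therefore invertible with zero Whitehead torsion. In particular, $K$ and $K'$ have equally many components.

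The matrix $E$ is a product of elementary matrices and basing changes. Hence
$$\det E/\det M=\pm g\qquad\text{for some }g\in\pi^{\rm ab}.$$
This ratio does not depend on the basings of $K$ and $K'$. We claim that $g$ is a square.

Let $\sigma:\pi\to\{\pm1\}$ be a homomorphism. The classes $U_i$ pair trivially with $\pi_2(V_2)$ and are dual to the $\gamma_i$. The same holds for the primed classes. So $\sigma(M_U)$ and $\sigma(M_\gamma)$ are inverse transposes, and
$$\sigma(\pm g)=\det\sigma(M_H).$$

The matrices $\sigma(M_H)$, as $\sigma$ varies, are isometries of the hyperbolic lattice $\mathbb Z^{2a}$, all congruent modulo 2. They have the same determinant. Indeed, if $1+2C$ is an isometry, then $v\cdot Cv=-Cv\cdot Cv$ is even for every $v$. Applying this to $e_i$, $f_i$ and $e_i+f_i$ in a hyperbolic basis shows that $\operatorname{tr}C$ is even. Then $\det(1+2C)\equiv1\pmod4$, so this determinant is $1$.

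It follows that $\sigma(g)=1$ for every $\sigma$, which proves the claim.

Finally, change the standard basing of one primed Hopf link. Changing its path by $g_0$ multiplies $\det E$ by $g_0^2$. The symmetry exchanging its two components multiplies $\det E$ by $-1$. Neither operation changes $M$, so we can arrange $\det E=\det M$. ∎

## 7. Proof of Theorem A

First let $h$ be a homeomorphism. It is isotopic to one that is a diffeomorphism on the three-dimensional boundary, and it is simple by Chapman's theorem [Ch]. Its Kervaire class vanishes, because that class is determined by the topological normal invariant. So it suffices to prove the general statement.

Put $W$ and $W'$ in the form given by Proposition 8. They have the same $N$, and hence the same $Q$. Choose a basing of $K$, and give its Hopf links the prescribed standard basings. Transport this basing through the slides to $K'\sqcup H^l$. By Lemma 6(3), $f$ is unchanged. The matrix $E$ for the transported basing is a product of elementary matrices, so $\det E=1$.

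The transported basing need not be the prescribed one on the primed Hopf links. We correct it as follows.

- Put their components in the prescribed last $2l$ positions by an even permutation, transposing two components of $K'$ if necessary.
- Correct their orientations and whiskers. Each time an operation is applied to a Hopf component, apply the inverse operation to a component of $K'$.

By Lemma 6(1) and (2), these corrections leave $f$ unchanged. They also leave $\det E$ unchanged. By Lemma 6(4), we now have
$$f(K,\Gamma)\otimes\zeta^{\otimes l}=f(K',h\Gamma)\otimes\zeta^{\otimes l}.$$
Since $\zeta$ is invertible,
$$f(K,\Gamma)=f(K',h\Gamma).\tag{3}$$

For these same basings, Proposition 8 gives $\det M=1$. Since $M$ has zero Whitehead torsion, its class in $K_1(\mathbb Z\pi)$ comes from $\pm\pi^{\rm ab}$. The determinant detects that subgroup, so the class is trivial.

Slides and basing changes act on the classes of the components in $N^{\rm ab}$ by the same matrices as on the handle bases. The Hopf components have trivial class. Therefore $r'=Mr$ in $N^{\rm ab}$, and Proposition 3 gives
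$$\delta(r)=\delta(r').\tag{4}$$

Substituting (3) and (4) into (2) gives $J(W,\Gamma)=J(W',h\Gamma)$. ∎
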